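\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sn}{\mathsf n}
\newcommand{\sU}{\mathsf U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\par\smallskip\noindent}

\begin{document}
\title{Polynomial lower bounds on Sobolev norms for $2d$ NLS with harmonic potential}
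\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Sobolev norms of solutions to the defocusing $2d$ cubic NLS with harmonic potential can grow polynomially in time. For a dense set of initial data, either the $\cH^s$ norm, with $s$ slightly below $3/2$, or the $\cH^4$ norm is finite at time zero and exceeds $t^\kappa$ along a sequence of times, for a fixed $\kappa>0$. Hence no bound of the form $t^\varepsilon$ holds for all solutions and all Sobolev indices. The growth is inserted in a possibly chaotic solution by a Lagrangian intersection argument, which is proved in the appendix.
\end{abstract}
\maketitle

\section{Introduction}

The transfer of energy to small scales in a Hamiltonian dispersive equation is commonly measured by the growth of high Sobolev norms. Polynomial upper bounds go back to \cite{B1,St}. For the defocusing cubic NLS on the torus, Bourgain \cite{B2} asked whether unbounded orbits exist, and conjectured that the growth is always $O(t^\varepsilon)$. Large finite growth was obtained in \cite{CKSTT,GK}, and unbounded orbits were found for modified nonlinearities in \cite{H} and on $\R\times\mathbb T^2$ in \cite{HPTV}. Very recently X. Chen \cite{Che} constructed solutions on $\mathbb T^2$ whose $H^s$ norm tends to infinity, with $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$ when $s>2$. None of these results gives an orbit with polynomial growth.

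We study this question for
\begin{equation}\label{nls}
i\partial_tu=Au+|u|^2u,\qquad u(0)=u_0,\qquad (t,x)\in\R\times\R^2,\qquad A=-\Delta+|x|^2,
\end{equation}
in the spaces $\cH^s$ with norm $\|A^{s/2}u\|_{L^2}$. For $s\ge0$ this norm is equivalent to $\|u\|_{H^s}+\|\la x\ra^su\|_{L^2}$. Mass and energy are conserved and control the $\cH^1$ norm, and \eqref{nls} is globally well-posed in $\cH^s$ for $s\geq1$. Planchon, Tzvetkov and Visciglia \cite{PTV} proved that
\begin{equation}\label{upper}
\|u(t)\|_{\cH^\sigma}\le C\la t\ra^{\frac{2(\sigma-1)}3+\varepsilon},\qquad\sigma=2,4,6,\dots
\end{equation}
(see also \cite{SZZ}), and asked for solutions with an unbounded Sobolev norm. Logarithmic growth is known when a decaying time dependent potential is added to the linear equation \cite{FR} or to \eqref{nls} \cite{Cha}.

Our main result is that polynomial growth occurs for \eqref{nls} itself. We denote by $\mathcal S$ the Schwartz space.

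\begin{thm}\label{main}
Let $\frac{89}{60}<s<\frac32$. There is $\kappa>0$ such that, for every nonempty open set $\mathcal O\subset\cH^s$, at least one of the following holds.
\begin{itemize}
\item[(a)] For $u_0$ in a residual subset of $\mathcal O$,
$\displaystyle\limsup_{t\to+\infty}t^{-\kappa}\|u(t)\|_{\cH^s}=\infty$.
\item[(b)] There is a nonempty open set $\mathcal O'\subset\mathcal O$ such that, for $u_0$ in a subset of $\mathcal O'\cap\mathcal S$ which is residual for the topology of $\mathcal S$,
$\displaystyle\limsup_{t\to+\infty}t^{-\kappa}\|u(t)\|_{\cH^4}=\infty$.
\end{itemize}
In particular, for a dense set of $u_0\in\cH^s$ there is $\sigma\in\{s,4\}$ such that
\[
u_0\in\cH^\sigma\qquad\text{and}\qquad\limsup_{t\to+\infty}t^{-\kappa}\|u(t)\|_{\cH^\sigma}=\infty .
\]
\end{thm}

Thus the analog of Bourgain's conjecture is false for \eqref{nls}, even for arbitrarily small data. In case (b), interpolation with $\cH^1$ gives the rate $t^{\kappa(\sigma-1)/3}$ in every $\cH^\sigma$, $\sigma\ge4$, which has the same form as \eqref{upper}.

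As in \cite{H,GG}, Baire's theorem reduces the proof to producing one large excursion near a given datum. The excursion is carried by a small solution $w$ which lives at distance about $R$ from the origin, and it takes a time $T\approx R^{2s}$. We build $w$ from a solution of the resonant equation in which a light wave packet turns around a Gaussian in phase space (Section \ref{sec:res}). Placing many copies with alternating signs, as in a diffraction grating, keeps $w$ away from the origin up to $O(R^{-\infty})$ (Section \ref{sec:array}).

The main difficulty is to add $w$ to a solution about which we only know an upper bound. The two barely interact, but an error may be amplified by $e^{CT}$, so no Gronwall argument is available. Instead we estimate the error in the \emph{Hamiltonian}, and only along unperturbed orbits. The rigidity of Lagrangian submanifolds then provides a true orbit with the desired endpoints, which we never control at intermediate times. The idea of producing orbits from $C^0$ information on a Hamiltonian comes from the finite dimensional work of Entov and Polterovich \cite{EP}. Symplectic rigidity was first applied to PDE by Kuksin \cite{K}.

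The theorem has three limitations. It does not decide which of (a) and (b) occurs, the exponent $\kappa$ is explicit but very small, and the lower bound holds only along a sequence of times. We expect (b) to hold in every open set, but we do not prove it.

\section{Functional framework and linear estimates}

We write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and for operator norms on it. The scalar product is linear in its first argument. We set
\[
U(t)=e^{-itA},\qquad P_{\le N}=\mathbf 1_{A\le N^2},\qquad P_{>N}=1-P_{\le N},\qquad \sn=\tfrac14(A-2),\qquad J=-i(x_1\partial_2-x_2\partial_1).
\]
If $f=P_{\le M}f$, then $\|f\|_{L^\infty}\le CM\|f\|$, and the tame product estimate in $\cH^l$ gives
\begin{equation}\label{prod}
\|P_{>N}(|f|^2f)\|\le C_l(M/N)^l\|f\|_{\cH^2}^3\qquad\text{for all }l.
\end{equation}
In the variable $f=U(-t)u$, equation \eqref{nls} reads
\begin{equation}\label{inter}
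i\dot f=\cT_t(f),\qquad \cT_t(f_1,f_2,f_3)=U(-t)\big[U(t)f_1\,\overline{U(t)f_2}\,U(t)f_3\big],
\end{equation}
where $\cT_t(f)=\cT_t(f,f,f)$ is the gradient of $H_t(f)=\frac14\|U(t)f\|_{L^4}^4$ for $\Re\la\cdot,\cdot\ra$. It is $\frac\pi2$-periodic in $t$. We call \emph{period} any interval $I$ of length $\frac\pi2$, and we put $\cB(f,g)=\|Uf\,Ug\|_{L^2(I\times\R^2)}$.

\begin{prop}
We have
\begin{gather}
\|Uf\|_{L^4(I\times\R^2)}\le C\|f\|,\qquad \cB(f,g)\le C\|f\|_{\cH^1}\|g\|_{\cH^{-1/4}},\label{bil}\\
\int_I\|\la x\ra^{-1}U(t)P_{>N}f\|^2dt\le CN^{-1}\|f\|^2.\label{smoothing}
\end{gather}
\end{prop}
\begin{proof}
The first bound is the Strichartz estimate. The second follows by dyadic summation from Poiret's estimate \cite{Po}, reproved in \cite[Appendix]{PTV}: if $f,g$ are localized at $\sqrt A\sim M$ and $\sqrt A\sim N$, with $M\le N$, then
\begin{equation}\label{poiret}
\cB(f,g)\le C(M/N)^{1/2}\|f\|\|g\|.
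\end{equation}
By orthogonality in time, it is enough to prove \eqref{smoothing} for an eigenfunction $\sum c_jh_j(x_1)h_{n-j}(x_2)$, where $h_j$ are the Hermite functions. Since $|h_j(y)|\le Cj^{-1/4}$ for $|y|\le\sqrt j$, we have $\int\la y\ra^{-2}h_j^2\le Cj^{-1/2}$. We use this in $x_1$ for $j\ge n/2$ and in $x_2$ for $j<n/2$.
\end{proof}

The continuous resonant operator of \cite{FGH,GHT} is, up to normalization, $\cT=4\int_I\cT_t\,dt$. For any pairing of the four indices,
\begin{equation}\label{CS}
|\la\cT(f_1,f_2,f_3),f_4\ra|\le4\,\cB(f_i,f_j)\,\cB(f_k,f_l).
\end{equation}
Let $\mathfrak g$ be the real span of $1$, $x_j$, $i\partial_j$, $J$, $\sn$, $X_1=|x|^2$ and $X_2=i(x\cdot\nabla+1)$. By \cite[Section 2]{GHT}, for $X\in\mathfrak g$,
\begin{equation}\label{leib}
X\cT(f_1,f_2,f_3)=\cT(Xf_1,f_2,f_3)-\cT(f_1,Xf_2,f_3)+\cT(f_1,f_2,Xf_3).
\end{equation}
So $e^{iX}$ commutes with $\cT$ and preserves $\cB$. For $X=1,x_j,i\partial_j,J$ it also commutes with each $\cT_t$. The differential of $\cT$ at $F$ is $\cL_Fh=2\cT(F,F,h)+\cT(F,h,F)$.

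Let $\varphi_{jk}$ be the special Hermite basis, with $\sn\varphi_{jk}=\frac{j+k}2\varphi_{jk}$ and $J\varphi_{jk}=(j-k)\varphi_{jk}$. Its radial elements are $e_n=\varphi_{nn}=\pi^{-1/2}L_n(|x|^2)e^{-|x|^2/2}$, and we put $G=e_0$. We have $\|e_n\|_{L^4}\le Cn^{-1/5}$ by \cite[Proposition 2.4]{IRT}, and
\begin{equation}\label{ladder}
X_1e_n=(2n+1)e_n-(n+1)e_{n+1}-ne_{n-1},\qquad X_2e_n=i(n+1)e_{n+1}-ine_{n-1}.
\end{equation}
By \eqref{leib}, $\cT(G,f,G)=\overline{\la f,G\ra}G$, and the operator $\beta f=\cT(G,G,f)$ is diagonal with eigenvalues $2\int e^{-|x|^2}|\varphi_{jk}|^2$. The classical integral $\int_0^\infty y^\alpha L_k^\alpha(y)^2e^{-2y}dy=(2k+\alpha)!/(k!^22^{2k+\alpha+1})$ gives
\begin{equation}\label{beta}
\beta\varphi_{jk}=2^{-j-k}\tbinom{j+k}{j}\varphi_{jk}.
\end{equation}
These eigenvalues tend to $0$. They equal $1$ on $G$ and $\frac12$ on $\varphi_{10},\varphi_{01},e_1$, and are at most $\frac38$ otherwise; this is the spectral gap at the Gaussian, see \cite{GN}. The radial eigenvalues $\beta_n=\Gamma(n+\frac12)/(\sqrt\pi\,\Gamma(n+1))$ are defined for real $n$, with $\beta_n^{(j)}=O(n^{-1/2-j})$ and $-\beta_n'\sim n^{-3/2}$. Finally \eqref{leib} gives
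\begin{equation}\label{comm}
[X,\beta]f=\cT(XG,G,f)-\cT(G,XG,f),\qquad \cT(G,e_1,e_n)=\tfrac12\beta_{n-1}e_{n-1},
\end{equation}
where the second identity is the first one with $X=X_1$, since $n(\beta_{n-1}-\beta_n)=\frac12\beta_{n-1}$.

\section{The Cauchy theory and consequences}

We also use the Galerkin equations $i\dot f=P_{\le N}\cT_t(f)$ on the range of $P_{\le N}$. They conserve mass and energy. For $k\ge2$ their flows converge to that of \eqref{inter} in $\cH^k$, uniformly on compact sets of data and of times, because $\cH^k$ is an algebra. Our first proposition shows that very high frequencies do not move.

\begin{prop}\label{frozen}
Let $k\ge2$. Let $f$ solve \eqref{inter} or a Galerkin equation, with $\|f(t_0)\|_{\cH^1}\le E$. For $|t-t_0|\le T$, $T\ge1$, we have
\[
\|f(t)\|_{\cH^k}+T^{-1}\|f(t)-f(t_0)\|_{\cH^{k+1/4}}\le C_{k,E}\big(\|f(t_0)\|_{\cH^k}+T^{4k}\big).
\]
\end{prop}
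\begin{proof}
Let $r\ge1$. By \cite[Propositions 3.1 and 3.2]{PTV}, on a time interval whose length depends only on $E$ and $r$, the norms of $u=Uf$ in Bourgain's spaces $X^{1,b}$ and $X^{r,b}$, for some $b>\frac12$, are bounded by $CE$ and $C\|f(t_0)\|_{\cH^r}$. This fixed point argument is not affected by a spectral projector. We claim that on this interval
\begin{equation}\label{onestep}
\|f(t)-f(t_0)\|_{\cH^{r+1/4}}\le C\|f(t_0)\|_{\cH^r}.
\end{equation}
We test Duhamel's formula against a unit vector of $\cH^{-r-1/4}$. We decompose this vector and the three factors $u$ into dyadic frequencies $N_0$ and $N_1\ge N_2\ge N_3$. If $N_0\le N_1^{1+\varepsilon}$, we use \eqref{poiret} on the factors $N_1,N_2$ and Strichartz on the others; both estimates transfer to $X^{0,b}$. We get
\[
C(N_2/N_1)^{1/2}N_1^{-r}N_2^{-1}N_3^{-1}N_0^{r+1/4}\|f(t_0)\|_{\cH^r},
\]
which is summable for small $\varepsilon$. If $N_0>N_1^{1+\varepsilon}$, the product estimate gains any power of $N_0$, as in \eqref{prod}. This proves \eqref{onestep}.

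Taking $r=k-\frac14$ and interpolating with the mass, we see that $y=\|f\|_{\cH^k}$ increases by at most $Cy^{1-1/(4k)}$ on each interval. This bounds the first term. Summing \eqref{onestep} with $r=k$ bounds the second.
\end{proof}

Next we show that a smooth solution needs a time $N^3$ to reach the frequency $N$. As in \cite{PTV}, we use a modified energy.

\begin{prop}\label{tails}
Let $0<\varepsilon<\frac1{10}$ and $l\ge1$. Let $u$ solve \eqref{nls} with $\|u(t)\|_{\cH^4}\le\Lambda$ on $[0,T]$, and set $\omega(N)=\sup_{[0,T]}\|P_{>N}u\|$. If $N$ is large and $1\le\Lambda\le N\le T\le N^3$, then
\[
\omega(2N)^2\le\|P_{>N}u_0\|^2+C\Lambda^8TN^{-3+3\varepsilon}\,\omega(N^{1-\varepsilon})^2+CN^{-l},\qquad C=C(\varepsilon,l).
\]
\end{prop}
\begin{proof}
We omit all errors which are $O(N^{-\infty})$. Let $N'=N^{1-\varepsilon}$, $\omega=\omega(N')$, $\varphi=P_{\le N'}u$, $v=u-\varphi$, $V=2|\varphi|^2$ and $W=\varphi^2$. Since $\|v\|_{L^\infty}\le C\Lambda N'^{-3}$,
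\[
|u|^2u=|\varphi|^2\varphi+Vv+W\bar v+E,\qquad\|E\|\le C\Lambda^2N'^{-3}\omega .
\]
By Sobolev embedding and the equation, $|V|+|W|\le C\Lambda^2\la x\ra^{-2}$ and $|\partial_tV|+|\partial_tW|\le C\Lambda^4\la x\ra^{-2}$.

For $M\sim N$, the function $P_{>M}(|\varphi|^2\varphi)$ is negligible by \eqref{prod}. The operators $P_{>2M}VP_{\le M}$ and $P_{>2M}WP_{\le M}$ are negligible as well. Indeed $\mathrm{ad}_A^jV$ is a sum of terms $(\partial^\alpha V)Z$, where $Z$ is a monomial in $(x,\nabla)$ of degree $d\le j$ and $|\alpha|+d\le2j$. So its norm on the range of $P_{\le M}$ is $O(\Lambda^2(NN')^j)$, while each commutator gains the spectral distance $M^2$.

Let $v_1=P_{>N/2}u$ and $v_2=P_{>N/4}u$. We have $\|(i\partial_t-A)v_2\|\le C\Lambda^2\omega$. Duhamel's formula on each period and \eqref{smoothing} give, for any function $|b|\le1$,
\begin{equation}\label{loc}
\int_0^T\|\la x\ra^{-1}b(A)v_2\|^2dt\le C\Lambda^4TN^{-1}\omega^2 .
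\end{equation}
Hence $F=(i\partial_t-A)v_1=P_{>N/2}(Vv_2+W\bar v_2+E)$ satisfies $\int_0^T\|F\|^2dt\le C\Lambda^8TN^{-1}\omega^2$.

Let $\chi=\chi(A)$ be a smooth step function at scale $N^2$, equal to $0$ below $N^2$ and to $1$ above $4N^2$. Then
\[
\frac d{dt}\la\chi u,u\ra=-i\la[\chi,V]v_1,v_1\ra+2\,\Im\la W\bar v_1,\chi v_1\ra+O(\Lambda^2N'^{-3}\omega^2).
\]
Write $\chi'(\lambda)=\int\varrho(y)e^{iy\lambda}dy$, with $\|\varrho\|_{L^1}\le CN^{-2}$, and define
\[
\mathcal V=\int_\R\int_0^1\varrho(y)e^{i\alpha yA}Ve^{i(1-\alpha)yA}d\alpha\,dy,\qquad
\mathcal W=\int_0^\infty\la W\,\overline{e^{-yA}v_1},\chi e^{-yA}v_1\ra\,dy .
\]
We have $[A,\mathcal V]=[\chi,V]$, and the linear flow contributes $i\la W\bar v_1,\chi v_1\ra$ to $\frac d{dt}\mathcal W$. So the first two terms above cancel in the derivative of
\[
\la\chi u,u\ra+\la\mathcal Vv_1,v_1\ra+2\,\Re\mathcal W .
\]
The two corrections are $O(\Lambda^2N^{-2}\omega^2)$. In the remaining terms of their derivative, either $V$ or $W$ is differentiated, or one factor $v_1$ is replaced by $F$. The integration in $y$ gives a factor $N^{-2}$. By \eqref{loc} and the bound on $F$, their integral over $[0,T]$ is $O(\Lambda^8TN^{-3}\omega^2)$.
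\end{proof}

\section{Modulated Gaussians for the resonant equation}\label{sec:res}

In this section $\Lambda$ is a large parameter, and
\[
n_0=\Lambda^3,\qquad\varpi=2\beta'_{n_0}<0,\qquad\tau_*=\pi/|\varpi|\sim\Lambda^{9/2},\qquad a=\Lambda^{-89/40},\qquad\eta=a^2\Lambda^{-1/10}.
\]
Note that $\eta\tau_*\sim\Lambda^{-1/20}$. We fix a smooth function $\zeta$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$.

\begin{prop}\label{resonant}
Let $l\ge30$. For large $\Lambda$ there is a smooth map $g:[0,\tau_*]\to\mathcal S$ such that, with constants independent of $\Lambda$:
\begin{itemize}
\item[(i)] $\|i\dot g-\cT(g)\|_{\cH^2}\le\Lambda^{-l}$, $\ \|g\|_{\cH^1}\le C$, and $\|g\|_{\cH^j}\le C_j\Lambda^{3j/2}$ for all $j$;
\item[(ii)] $\|\Delta g(0)\|\le C$ and $\|\zeta(\Lambda^{-3/2}|\nabla|)g(\tau_*)\|\ge a/2$;
\item[(iii)] every solution of $i\dot h=\cL_gh$ satisfies $\|h(\tau)\|\le C\Lambda^{12}\|h(\tau')\|$ for $\tau'\le\tau$.
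\end{itemize}
\end{prop}

\begin{proof}
\step{First step: classes of wave packets}
Let $f=\sum f_n(\tau)e_n$ depend on $\Lambda$. We write $f\in\cC_q$ if $f_n=0$ for $|n-qn_0|>C\Lambda$, and if
\[
\|(\tau_*\partial_\tau)^i(X_1/\Lambda)^jf\|\le C_{ij}\qquad\text{for all }i,j,
\]
uniformly in $\Lambda$. Thus $\cC_q=0$ for $q<0$. Bounds on scalar functions in the second step are understood to hold for all derivatives $(\tau_*\partial_\tau)^i$.

If $q\ge1$, Cauchy--Schwarz in $n$ gives $\|Uf\|_{L^4}\le C\Lambda^{1/2}n_0^{-1/5}\|f\|=C\Lambda^{-1/10}\|f\|$. So by \eqref{leib}, $\cT$ maps $\cC_{q_1}\times\cC_{q_2}\times\cC_{q_3}$ to $\cC_{q_1-q_2+q_3}$, with a gain $\Lambda^{-1/10}$ unless all $q_i$ vanish.

Let $\partial$ be the difference operator in $n$. By \eqref{ladder}, $(X_1f)_n=-n(\partial^2f)_{n-1}-(\partial f)_n$. For $q\ge1$, $X_1/\Lambda$ is therefore elliptic of order two in $\Lambda\partial$ on the support of $f$, and one may replace it by $\Lambda\partial$ in the definition of $\cC_q$. It follows that $\cC_q$ is preserved by $X_1/\Lambda$, by $X_2/\Lambda^2$, and by multipliers $b(\sn)$ with $b^{(j)}=O(\Lambda^{-j})$ on the support. The class $\cC_0$ is preserved by the first two operators and by all bounded multipliers.

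\step{Second step: construction of $g$}
Let $X_0=1-\sn/n_0$, which maps $\cC_1$ to $\Lambda^{-2}\cC_1$. With real functions $\lambda_j(\tau)$ to be chosen, put
\[
\Xi=\lambda_0X_0+\lambda_1X_1+\lambda_2X_2,\qquad\cY=\varpi\sn+\Xi,\qquad i\dot\cG=\cG(1+\cY),\qquad\cG(0)=e^{i\pi\sn}.
\]
The unitary operator $\cG$ commutes with $\cT$. For $g=\cG F$, the equation $i\dot g=\cT(g)$ becomes
\begin{equation}\label{Feq}
i\dot F=\cT(F)-(1+\cY)F .
\end{equation}
We take $F=cG+\phi$, where $c$ is real, $\phi=\sum_{q\ge0}e^{iq\mu\tau}\phi_q$, $\phi_0\perp G,e_1$, and $\mu=1-2\beta_{n_0}+\varpi n_0$. Then
\[
\cT(F)=c^3G+2c^2\beta\phi+\cR,\qquad\cR=2c\,\cT(\phi,\phi,G)+c\,\cT(\phi,G,\phi)+\cT(\phi).
\]
We expand $\cR=\sum e^{iq\mu\tau}\cR_q$ by multilinearity. Equation \eqref{Feq} follows from the system
\begin{gather}
i\dot\phi_q=M_q\phi_q+\mathcal F_q,\qquad M_q=q\mu-1+2\beta-\varpi\sn,\qquad\mathcal F_q=2(c^2-1)\beta\phi_q-\Xi\phi_q+\cR_q,\label{sys1}\\
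c(\lambda_1-i\lambda_2)=\la\Xi\phi_0-\cR_0,e_1\ra,\qquad\dot c=\Im\la\cR_0,G\ra,\qquad\lambda_0=c^2-1-\lambda_1+c^{-1}\Re\la\cR_0,G\ra,\label{sys2}
\end{gather}
where for $q=0$ we keep in \eqref{sys1} only the components on $e_n$, $n\ge2$. We prescribe $c(0)=1$ and $\phi_1(0)=a\Lambda^{-1/2}\sum\chi_*(\frac{n-n_0}\Lambda)e_n$, with $\chi_*\in C_0^\infty$ and $\int|\chi_*|^2=1$.

We solve this system by iteration, starting from $c=1$, $\phi_1=\phi_1(0)$ and all other unknowns equal to zero. The new $\phi_1$ and $c$ are obtained by integrating in $\tau$. The new $\phi_q$, $q\neq1$, is $M_q^{-1}(i\dot\phi_q-\mathcal F_q)$, and the new $\lambda_j$ are read from \eqref{sys2}. Each iterate has finitely many harmonics. We claim that the following sizes are preserved:
\begin{equation}\label{sizes}
\phi_1\in a\,\cC_1,\quad\phi_q\in\eta\,\cC_q\ (q\ne1),\quad c-1,\lambda_0=O(\eta),\quad\lambda_1=O(a^2\Lambda^{-3/2}),\quad\lambda_2=O(a^2\Lambda^{-5/2}).
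\end{equation}

First, $M_1=2\beta-2\beta_{n_0}-\varpi(\sn-n_0)$ maps $\cC_1$ to $\Lambda^{-11/2}\cC_1$. For $q\ne1$, $M_q^{-1}$ preserves $\cC_q$, because $M_0\le-\frac14+o(1)$ on the relevant modes and $M_q=q-1+o(1)$ for $q\ge2$.

Next, the first step gives $\mathcal F_1\in a\eta\,\cC_1$. For $q\ne1$, the terms of $\mathcal F_q$ which are quadratic in $\phi_1$ lie in $\eta\,\cC_q$, and the others in $a\eta\,\cC_q$.

Finally, writing $\phi_1=\sum v_ne_n$ and using \eqref{comm},
\[
\la\cR_0,G\ra=2c\la\beta\phi_1,\phi_1\ra+O(\eta^2),\qquad\la\cR_0,e_1\ra=c\sum\beta_{n-1}v_n\bar v_{n-1}+O(\eta^2).
\]
Both main terms are $O(a^2\Lambda^{-3/2})$. The first is real. The imaginary part of the second is $c\,\Im\sum\beta_{n-1}(v_n-v_{n-1})\bar v_{n-1}=O(a^2\Lambda^{-5/2})$. This proves the claim.

The same estimates apply to differences. Measure each unknown relative to its size in \eqref{sizes}. Then the new $\phi_1$ and $c$ have Lipschitz constant $O(\Lambda^{-1/20})$ in all unknowns. The other new unknowns have Lipschitz constant $O(1)$ in $(\phi_1,c)$ and $O(\Lambda^{-1/20})$ in the rest. So two iterations gain $\Lambda^{-1/20}$. After a number of iterations depending only on $l$, \eqref{Feq} holds up to $O(\Lambda^{-l-4})$ in $L^2$, and both $F$ and the error involve only modes $n\le Cn_0$.

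Since $\tau_*(|\lambda_0|+|\lambda_1|+|\lambda_2|)=o(1)$, the adjoint action of $\cG(\tau)$ on $\mathfrak g$ differs by $o(1)$ from that of $e^{i(\pi-\varpi\tau)\sn}$. In particular $\cG$ is uniformly bounded on each $\cH^j$, and (i) follows.

The operator $\cG(0)$ is the inverse Fourier transform, so $\|\Delta g(0)\|=\|X_1F(0)\|\le C$. At time $\tau_*$, the operator $e^{2\pi i\sn}$ is the parity and commutes with $-\Delta=4\sn+2-X_1$. Hence $\|(-\Delta-4n_0)\cG\phi_1\|=o(an_0)$, while $\|\phi_1\|=a(1+o(1))$. The other terms of $F$ contribute $O(\Lambda^{-3}+\eta)=o(a)$ to the second norm in (ii). This proves (ii).

\step{Third step: removing the neutral modes}
Let $V=e^{i\mu\tau}\phi_1$. Then $\cL_F=\cL_G+\cL^1+O(\eta)$, where
\[
\cL^1r=2\cT(G,V,r)+2\cT(V,G,r)+2\cT(G,r,V)
\]
is symmetric for $\Re\la\cdot,\cdot\ra$. We have $\cL^1G=4\beta V$, and $\cL^1(iXG)=2i[X,\beta]V$ for $X\in\mathfrak g$, by \eqref{comm}. By \eqref{ladder},
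\[
([X_1,\beta]V)_n=\tfrac12(\beta_nV_{n+1}-\beta_{n-1}V_{n-1}),\qquad([X_2,\beta]V)_n=\tfrac i2(\beta_nV_{n+1}+\beta_{n-1}V_{n-1}).
\]
The operators $x_j$ and $i\partial_j$ map $e_n$ to combinations of $\varphi_{n\pm1,n}$ and $\varphi_{n,n\pm1}$ with coefficients $O(\sqrt n)$. On these functions $\beta$ equals $\beta_n$ or $\beta_{n+1}$, so the corresponding commutators are $O(a/n_0)$. Since $e_1=-iX_2G=(1-X_1)G$ and $a\Lambda^{-5/2}\le\eta$, we obtain
\begin{equation}\label{couple}
\|\cL^1G\|+\|\cL^1e_1\|\le Ca\Lambda^{-3/2},\qquad\|\cL^1\varphi\|\le C\eta\|\varphi\|\quad\text{for }\varphi\in i\R e_1\oplus\C\varphi_{10}\oplus\C\varphi_{01}.
\end{equation}

Let $\mathfrak z\subset\mathfrak g$ be spanned by $X_0,X_1,X_2,x_j,i\partial_j$. The map $X\mapsto XG$ is an isomorphism from $\mathfrak z$ onto $E_1=\R G\oplus\C e_1\oplus\C\varphi_{10}\oplus\C\varphi_{01}$. Let $P'$ be the projector onto $E'=\{G,e_1,\varphi_{10},\varphi_{01}\}^\perp$. For a solution $h$ with Schwartz datum we write
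\[
h=iZg+\cG r,\qquad Z(\tau)\in\mathfrak g,\qquad r=\rho G+r',\quad\rho\in\R,\quad r'\in E'.
\]
At time $\tau'$ we can do so with $\cG^{-1}Z\cG\in\mathfrak z$ and $|Z|+\|r\|\le C\|h\|$. Since $\cL_g(iZg)=iZ\cT(g)$ by \eqref{leib},
\begin{equation}\label{req}
i\dot r=(\cL_F-1-\cY)r+Z'F+O(\Lambda^{-l}|Z|),\qquad Z'=\cG^{-1}\dot Z\cG .
\end{equation}
We choose $Z'=z_0X_0+z_1X_1+z_2X_2+Z_3\in\mathfrak z$, with $Z_3$ linear in $(x,i\nabla)$, so that the right side is orthogonal to $E_1$ for $\Re\la\cdot,\cdot\ra$. This preserves the form of $r$.

Put $b=|\Re\la h,g\ra|+\Lambda^{-l}|Z|$. From $\Re\la h,g\ra=c\rho+\Re\la r',\phi\ra$ we get $|\rho|\le C(a\|r'\|+b)$. The projection of $(\cL_G-1-\cY)r$ on $E_1$ is $2\rho G+O(\eta\|r\|)$, and that of $Z'F$ is $Z'G+O(\eta|Z'|)$. So \eqref{couple} gives
\[
|z_0|\le C(a\|r'\|+b),\qquad|z_1|\le C(a\Lambda^{-3/2}\|r'\|+b),\qquad|z_2|+|Z_3|\le C(\eta\|r'\|+b).
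\]
Consequently
\[
\|Z'\phi\|\le Ca\big(\Lambda^{-2}|z_0|+\Lambda|z_1|+\Lambda^2|z_2|+\Lambda^{3/2}|Z_3|\big)\le C(\eta\|r'\|+b).
\]
With $\Omega=1-2\beta$, the projection of \eqref{req} on $E'$ is therefore
\begin{equation}\label{rprime}
i\dot r'=-(\Omega+\cY)r'+P'\cL^1r'+O(\eta\|r'\|+b).
\end{equation}

\step{Fourth step: a modified energy}
Self-adjoint terms do not change $\|r'\|$, so
\[
\frac d{d\tau}\|r'\|^2=4\,\Im\la\cT(G,r',V),r'\ra+O(\eta\|r'\|^2+b\|r'\|).
\]
Let $\nu=1-2\beta_{n_0}$, and expand the two factors $r'$ on the basis $\varphi_{jk}$. The corresponding eigenvalues $\Omega_1,\Omega_2$ of $\Omega$ lie in $[\frac14,1]$. A term vanishes unless the two values of $\sn$ add up to $n_0+O(\Lambda)$, and then one of $\Omega_1,\Omega_2$ is $1-o(1)$. Hence $\nu-\Omega_1-\Omega_2\in[-2,-\frac18]$. Choose $\psi\in\mathcal S(\R)$ with $i\xi\int\psi(y)e^{iy\xi}dy=1$ for $\xi$ in this interval, and set
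\[
\mathcal M=\int\psi(y)e^{i\nu y}\la\cT(G,e^{iy\Omega}r',V),e^{iy\Omega}r'\ra\,dy=O(a\Lambda^{-1/10}\|r'\|^2).
\]
We have
\[
\dot r'=i(\Omega+\cY)r'+O(a\|r'\|+b),\qquad\dot V=i(\nu+\cY)V+O(a\Lambda^{-7/2}),\qquad\cY G=O(\eta).
\]
Moreover $[\cY,e^{iy\Omega}]=O(\eta|y|)$ by \eqref{comm}. In $\dot{\mathcal M}$ the terms containing $\cY$ cancel by \eqref{leib}, up to these errors. Thus
\[
\frac d{d\tau}\big(\|r'\|^2-4\,\Im\mathcal M\big)=O(\eta\|r'\|^2+b\|r'\|).
\]
Since $\eta\tau_*\le1$, we get $\sup\|r'\|\le C(\|h(\tau')\|+\tau_*\sup b)$. Integrating $Z'$, we get $\sup|Z|\le C(\tau_*\|h(\tau')\|+\tau_*^2\sup b)$.

It remains to note that $\|h\|\le C(\Lambda^3|Z|+\|r\|)$, and that $|\frac d{d\tau}\Re\la h,g\ra|\le\Lambda^{-l}\|h\|$ because $\cL_g(ig)=i\cT(g)$. As $l\ge30$, we deduce $\sup b\le C\|h(\tau')\|$. Then (iii) follows from $\Lambda^3\tau_*^2\sim\Lambda^{12}$.
\end{proof}

\section{A growing solution which avoids the origin}\label{sec:array}

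From now on $s$ is as in Theorem \ref{main} and $R$ is large. We set
\begin{gather*}
\gamma=\tfrac12\big(3s-\tfrac{89}{20}\big)>0,\qquad\theta=\tfrac{3-2s}{30},\qquad D=R^\theta,\qquad Q=D^{1/100},\qquad\Lambda=Q^{1/300},\\
m=R^{-2s}Q^{-1}\Lambda^{-\gamma},\qquad T=2\pi\tau_*/m,
\end{gather*}
so that $R^{2s}\le T\le R^{2s}D$. Let $\Pi$ be the joint spectral projector of $J$ and $A$ on
\[
|J|>R^2/D,\qquad A\le R^2D^2 .
\]
It commutes with $U(t)$. Its range does not interact with lower frequencies:

\begin{lem}\label{avoid}
If $e=\Pi e$ and $f=P_{\le R/D^4}f$, then $\|ef\|=O(R^{-\infty})\|e\|\|f\|$.
\end{lem}
\begin{proof}
Let $\chi$ be the indicator function of $|x|\le R/D^3$. It commutes with $J$, so
\[
\|\chi e\|\le(D/R^2)^j\|\chi J^je\|\le C_j(D/R^2)^j(R/D^3)^j(RD)^j\|e\|=C_jD^{-j}\|e\|.
\]
Also $\|(1-\chi)f\|\le(D^3/R)^j\||x|^jf\|\le C_jD^{-j}\|f\|$. The $L^\infty$ norms cost only a fixed power of $R$.
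\end{proof}

\begin{prop}\label{machine}
There is a smooth map $w$ from $[0,T]$ to the range of $\Pi$ with the following properties, where $\cK_t$ denotes the differential of $\cT_t$ at $w(t)$.
\begin{itemize}
\item[(i)] $i\dot w=\cT_t(w)+O(R^{-\infty})$ in $L^2$, $\ \|w\|^2\le CQm$, and $\|\cK_t\|\le CR^{2-2s}D^2$.
\item[(ii)] $\|w(0)\|_{\cH^s}^2\le C\Lambda^{-\gamma}$ and $\|w(T)\|_{\cH^s}^2\ge\Lambda^\gamma/C$.
\item[(iii)] $\|\int_{I'}\cK_t(1-\Pi)\,dt\|\le Cm/Q$ for every interval $I'\subset[0,T]$ of length at most $\frac\pi2$.
\item[(iv)] The solution of $i\dot S_t=\Pi\cK_t\Pi S_t$, $S_0=1$, satisfies $\|S_t\|\le C\Lambda^{12}$.
\end{itemize}
\end{prop}

\begin{proof}
\step{First step: an array of copies}
Let $g$ be given by Proposition \ref{resonant} with $l=3000$. Let $\Theta=-e^{-iDJ/R^2}$ be minus the rotation of angle $D/R^2$. With $p_0=(R,0)$, define
\[
\sU_0f(x)=Rf(R(x-p_0)),\qquad\sU_j=\Theta^j\sU_0,\qquad|j|\le2Q .
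\]
These unitary operators commute with $\cT$. Let $p_j$ be the rotated centers, and let $\mathbf 1_j$ be the indicator function of the disc of center $p_j$ and radius $D/(4R)$. These discs are disjoint, and $\|(1-\mathbf 1_j)\sU_jf\|\le CD^{-1}\|f\|_{\cH^1}$. Therefore
\begin{equation}\label{orth}
\Big\|\sum\sU_jf_j\Big\|=\Big(\sum\|f_j\|^2\Big)^{1/2}+O(Q^2/D)\qquad\text{if }\|f_j\|_{\cH^1}\le Q .
\end{equation}

We claim that, for $\|f\|_{\cH^1}+\|f'\|_{\cH^1}+\|h\|\le C$ and $i\ne j$,
\begin{equation}\label{weak}
\cB(\sU_jf,(1-\mathbf 1_j)h)+\cB(\sU_jf,\sU_if')+\cB(\sU_jf,(1-\Pi)h)\le CD^{-1/8}.
\end{equation}
By \eqref{bil} and the invariance of $\cB$,
\[
\cB(\sU_jf,h)\le C\|\sU_j^{-1}h\|_{\cH^{-1/4}}\le C\|\la R(x-p_j)\ra^{-1/4}h\|,
\]
which bounds the first two terms. For the third there are two cases.
\begin{itemize}
\item If $h=P_{>RD}h$, we use $\|\sU_j^{-1}h\|_{\cH^{-1}}\le CR\|h\|_{\cH^{-1}}\le C/D$ and interpolate with $L^2$.
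\item If $h$ has angular frequencies at most $R^2/D$, we apply Bernstein's inequality on each circle. The disc $|x-p_j|\le D^{1/2}/R$ lies in a sector of angle $CD^{1/2}/R^2$, so it carries a mass at most $CD^{-1/2}$. Outside this disc the weight is at most $D^{-1/8}$.
\end{itemize}

Fix $\chi\in C_0^\infty(-1,1)$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $|y|\le Q$ put
\[
W^y(\tau)=\sum_jg_j(\tau),\qquad g_j(\tau)=\chi_j\sU_jg(\chi_j^2\tau),\qquad\chi_j=\chi\big(\tfrac{j-y}Q\big).
\]
We drop the index $y$ when it plays no role. By \eqref{CS}, \eqref{orth} and \eqref{weak},
\begin{gather*}
\|W\|^2+\|UW\|_{L^4(I\times\R^2)}^4\le CQ,\qquad i\dot W=\cT(W)+O(Q^{-9}),\\
\cL_W=\sum_j\mathbf 1_j\cL_{g_j}\mathbf 1_j+O(Q^{-9}),\qquad\mathbf 1_j\cL_{g_j}\mathbf 1_j=\cL_{g_j}+O(Q^{-9}).
\end{gather*}
Since $\Lambda^{12}\tau_*\ll Q$, a bound $C\Lambda^{12}$ on a propagator survives perturbations of size $O(1/Q)$ of the generator. The sum above is block diagonal. So Proposition \ref{resonant}(iii) shows that the propagator of $i\dot h=\cL_Wh$ is bounded by $C\Lambda^{12}$.

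\step{Second step: the exact solution}
Let $\sqrt m\,f^y$ solve \eqref{inter} with $f^y(0)=W^y(0)$, and let $\tau=mt/(2\pi)$. By the Strichartz estimates, $f$ varies by $O(mQ^{3/2})$ over a period, both in $L^2$ and in the norm $\|U\cdot\|_{L^4}$, and
\[
f(t+\tfrac\pi2)=f(t)-\tfrac{im}4\cT(f(t))+O(m^2Q^{5/2}).
\]
The function $W(\tau)$ satisfies the same recursion up to $O(mQ^{-9})$. So the difference $d=f-W$ obeys
\[
d(t+\tfrac\pi2)=(1-\tfrac{im}4\cL_W)d(t)+O(mQ^{-9}+mQ^{1/2}\|d(t)\|^2).
\]
Each factor $1-\frac{im}4\cL_W$ is within $O(m^2Q^2)$ of the propagator of $\cL_W$ over a step $m/4$. Hence products of these factors are bounded by $C\Lambda^{12}$, and a bootstrap gives
\begin{equation}\label{close}
\|f(t)-W(\tau)\|\le Q^{-8},\qquad0\le t\le T .
\end{equation}
It follows that the linearization of \eqref{inter} at $\sqrt mf$ acts over a period as $1-\frac{im}4\cL_W+O(mQ^{-7})$. Its propagator is then bounded by $C\Lambda^{12}$ as well.

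\step{Third step: localization}
Consider a smooth family of solutions $\sqrt m f$, depending on a real parameter, to which the second step applies. Suppose that the $k$-th derivative of $f(0)$ in the parameter has norm at most $C_kQ^{1/2}\sigma^k$, for all $k\ge1$. Let $d_k$ be the supremum of the $L^2$ norm, and of the Strichartz norm on periods, of the $k$-th derivative of $f$. Let $d_0=CQ^{1/4}$, which bounds the Strichartz norm of $f$. The $k$-th derivative solves the linearized equation with a trilinear source, so
\[
d_k\le C_k\Lambda^{17}\Big(Q^{1/2}\sigma^k+\sum_{k_1+k_2+k_3=k,\ k_i<k}d_{k_1}d_{k_2}d_{k_3}\Big).
\]
By induction, $d_k\le C_k\Lambda^{-17}Q^{-1/4}(\Lambda^{34}Q^{3/4}\sigma)^k$ for $k\geq1$. We use this twice.

First we take the families $e^{iyX}f^0$ with $X=x_j$ or $i\partial_j$, for which $\sigma=RQ$ is admissible. We get $\|f^0\|_{\cH^k}\le C_k(RQ^2)^k$, and so $P_{>RD}f^0=O(R^{-\infty})$.

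Next we take the family $f^y$, for which $\sigma=1/Q$ is admissible by \eqref{orth}. We get $\|\partial_y^kf^y\|\le C_kQ^{-k/8}$. Now $W^{y+1}(0)=\Theta W^y(0)$ and $\Theta$ is a symmetry of \eqref{inter}, so $f^{y+1}=\Theta f^y$. Thus $(\Theta-1)^kf^0$ is a $k$-th finite difference in $y$, and its norm is at most $C_kQ^{-k/8}$. On the subspace $|J|\le R^2/D$ we have $|\Theta-1|\ge1$. Altogether
\[
(1-\Pi)f^0=O(R^{-\infty}).
\]
By interpolation this also holds in $\cH^2$, and for $\partial_tf^0$ in $L^2$, since higher derivatives of $f^0$ are bounded by powers of $R$.

\step{Fourth step: conclusion}
We set $w=\sqrt m\,\Pi f^0$. Then (i) holds, because $\|\cK_t\|\le3\|U(t)w\|_{L^\infty}^2\le CR^2D^2Qm$.

By \eqref{orth} and Proposition \ref{resonant}(ii), $\|W(0)\|\le CQ^{1/2}$ and $\|AW(0)\|\le CR^2Q^{1/2}$. Hence $\|w(0)\|_{\cH^s}^2\le CmQR^{2s}=C\Lambda^{-\gamma}$. At time $T$ we apply $\zeta(R^{-1}\Lambda^{-3/2}|\nabla|)$, and use \eqref{orth}, \eqref{close} and the copies with $\chi_j=1$. We obtain
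\[
C\|w(T)\|_{\cH^s}^2\ge(R\Lambda^{3/2})^{2s}mQa^2=\Lambda^\gamma,
\]
which proves (ii).

For unit vectors $h,h'$, Cauchy--Schwarz, \eqref{weak} and \eqref{close} give
\[
\Big|\int_{I'}\la\cK_t(1-\Pi)h,h'\ra dt\Big|\le3\|Uw\,U(1-\Pi)h\|_{L^2_{t,x}}\|Uw\,Uh'\|_{L^2_{t,x}}\le Cm(QD^{-1/8}+Q^{-8})Q^{1/4}.
\]
This proves (iii). In particular the integral of $\Pi\cK_t\Pi$ over a period is $\frac m4\cL_W+O(m/Q)$, and its integral over a shorter interval is $O(mQ)$. We also have $\|\cK_t\|\le R^{-1/2}$. An integration by parts in Duhamel's formula then shows that the propagator in (iv) acts over a period as $1-\frac{im}4\cL_W+O(m/Q)$. This proves (iv).
\end{proof}

\section{Lagrangian isotopies and proof of Theorem \ref{main}}

On $\C^n$ we use the standard symplectic form, for which Hamilton's equations read $i\dot z=\nabla F$. For $n\ge2$ and $\delta>0$ the set
\[
\Sigma(n,\delta)=\{e^{i\vartheta}x:\ \vartheta\in\R,\ x\in\R^n,\ |x|=\delta\}
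\]
is a closed Lagrangian submanifold, see \cite{ALP}. The next lemma is proved in the appendix. Its point is that the small radii $\delta_j$, $j\ge1$, do not enter the second assumption.

\begin{lem}\label{sympl}
Let $\Sigma$ be a translate of $\prod_{j=0}^n\Sigma(n_j,\delta_j)$ in $\prod_{j=0}^n\C^{n_j}$. Let $\mathcal I_t$, $0\le t\le T$, be the flow of a Hamiltonian $F_t$, piecewise smooth in $t$. Assume that
\[
|(\mathcal I_tz-z)_j|\le\delta_j/3\quad\text{for }z\in\Sigma,\ j\ge1,\ 0\le t\le T,\qquad\qquad\int_0^T\max_{\mathcal I_t(\Sigma)}|F_t|\,dt<\delta_0^2/4 .
\]
Then $\mathcal I_T(\Sigma)$ intersects $\Sigma$.
\end{lem}

We now set $\kappa=10^{-6}\gamma\theta$.

\begin{prop}\label{key}
Let $k\ge10$ be an integer, and let $u_*$ be a finite combination of Hermite functions. Assume that $\|u(t)\|_{\cH^4}\le M\la t\ra^\kappa$ for all $t\ge0$ and all data in a neighborhood of $u_*$ in $\cH^k$. Then for every large $R$ there is a solution of \eqref{nls} such that
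\[
\|u(0)-u_*\|_{\cH^s}=o(1)\quad\text{as }R\to\infty,\qquad\|u(T)\|_{\cH^s}\ge T^{2\kappa}.
\]
\end{prop}

\begin{proof}
Let $N=R^{C_1}$, where $C_1$ is large in terms of $k$. Let $E_0$ be the range of $P_{\le N}$ and, for $j\geq1$, let $E_j$ be the range of $P_{\le2^jN}-P_{\le2^{j-1}N}$. We identify $E_j$ with $\C^{n_j}$ by an orthonormal basis, and put
\[
\delta_j=(2^jN)^{-k-1/8},\qquad\delta=\delta_0,\qquad\delta'=\Lambda^{12}\delta,\qquad\Sigma_n=u_*+\prod_{j=0}^n\Sigma(n_j,\delta_j),\quad n\le\infty .
\]
The set $\Sigma_\infty$ is compact in $\cH^k$ and lies within $CN^{-1/8}$ of $u_*$ in this space. Since $\delta$ is a fixed power of $R$, errors which are $O(R^{-\infty})$ will be negligible.

\step{First step: the unperturbed orbits}
Let $f$ solve \eqref{inter} with datum in $\Sigma_\infty$. By assumption $\|f\|_{\cH^4}\le\Lambda$ on $[0,T]$. For frequencies $N'$ between $R/D^6$ and $R$, and small $\varepsilon$, we have $C\Lambda^8TN'^{-3+3\varepsilon}\le R^{-\theta}$. So Proposition \ref{tails} gives
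\[
\omega(2N')^2\le C\delta^2+R^{-\theta}\omega(N'^{1-\varepsilon})^2 .
\]
Choose an integer $p$ with $R^{-p\theta}\le\delta^2$. Then choose $\varepsilon$ so small that $p$ steps of this recursion fit between $R/D^6$ and $R/D^5$. We obtain
\begin{equation}\label{conf}
\|f(t)\|_{\cH^4}\le C\Lambda,\qquad\|P_{>R/D^5}f(t)\|\le C\delta,\qquad0\le t\le T .
\end{equation}

Let $\Phi_t$ be the Galerkin flow on $E=E_0\oplus\dots\oplus E_n$, which is the Hamiltonian flow of the restriction of $H_t$. For $R$ fixed and $n$ large enough, \eqref{conf} also holds for $f=\Phi_tz$, $z\in\Sigma_n$. From now on $f$ is such an orbit. By Proposition \ref{frozen}, $\|f(t)-z\|_{\cH^{k+1/4}}\le R^{C_2}$, where $C_2$ depends only on $k$. Hence, for $C_1$ large,
\begin{equation}\label{static}
\|(f(t)-z)_j\|\le CR^{C_2}(2^jN)^{-k-1/4}\le\delta_j/10,\qquad j\ge1 .
\end{equation}

Let $j_1$ be the first index with $\delta_{j_1}\le R^{-5/2}\delta$, and let $N_1=2^{j_1}N\le CRN$. Put $P=P_{\le N_1}-P_{\le R/D^4}$, so that $\Pi\le P$. We split $f=f_{lo}+Pf+f_{hi}$, with $f_{lo}=P_{\le R/D^4}f$. By \eqref{conf} and \eqref{static},
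\begin{equation}\label{split}
\|Pf\|\le C\delta,\qquad\|f_{hi}\|\le CR^{-5/2}\delta,\qquad\|f_{hi}\|_{\cH^2}\le CN_1^2\delta .
\end{equation}

\step{Second step: a reference isotopy}
Let $w$, $\cK_t$ and $S_t$ be as in Proposition \ref{machine}. The operator $\cK_t^\perp=P\cK_tP-\Pi\cK_t\Pi$ is symmetric for $\Re\la\cdot,\cdot\ra$. It is small only after integration in time, so we remove its oscillating part. Divide $[0,T]$ into intervals of length between $1$ and $\frac\pi2$, and let $\overline\cK_t$ be the mean of $\cK^\perp$ on the interval containing $t$. Define
\[
Y_t=\int_0^t(\cK_{t'}^\perp-\overline\cK_{t'})\,dt',\qquad B_t=\exp(-iY_t).
\]
The maps $B_t$ are real linear and symplectic, and equal the identity on the kernel of $P$. By Proposition \ref{machine}(i) and (iii),
\begin{equation}\label{Bt}
\|\overline\cK_t\|+\|B_t-1\|+\|i\dot B_tB_t^{-1}-\cK_t^\perp\|\le Cm/Q .
\end{equation}
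Our reference isotopy of $E$ is
\[
\Psi_t(z)=w(t)+B_tS_t\Phi_t(z).
\]
Write $f=\Phi_tz$, $f_1=S_tf$ and $f_2=B_tf_1$. By the composition rule for Hamiltonian flows, $\Psi_t$ is generated by the Hamiltonian
\[
\tilde H_t(w+f_2)=H_t(w)+\Re\la i\dot w,f_2\ra+\tfrac12\Re\la i\dot B_tB_t^{-1}f_2,f_2\ra+\tfrac12\Re\la\cK_t\Pi f_1,\Pi f_1\ra+H_t(f).
\]

\step{Third step: comparison of the Hamiltonians}
Let $z\in\Sigma_n$. The functions $f,f_1,f_2$ have the same parts $f_{lo}$ and $f_{hi}$, and
\[
\|Pf_1\|+\|Pf_2\|\le C\delta',\qquad\|f_2-f_1\|\le C\delta'm/Q .
\]
Expanding the quartic function $H_t$ and using Proposition \ref{machine}(i), we find that $(H_t-\tilde H_t)(\Psi_tz)=I+II+III+O(R^{-\infty})$, where
\begin{align*}
I&=\tfrac12\Re\big(\la\cK_tf_2,f_2\ra-\la i\dot B_tB_t^{-1}f_2,f_2\ra-\la\cK_t\Pi f_1,\Pi f_1\ra\big),\\
II&=\Re\la\cT_t(f_2),w\ra+H_t(f_1)-H_t(f),\qquad\qquad III=H_t(f_2)-H_t(f_1).
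\end{align*}

In $I$, the part $f_{lo}$ is negligible by Lemma \ref{avoid}. By \eqref{split}, the part $f_{hi}$ contributes at most $C\|\cK_t\|R^{-5/2}\delta'^2\le C\delta'^2m/Q$. The remaining terms cancel up to $C\delta'^2m/Q$, by \eqref{Bt} and the definition of $\cK_t^\perp$.

Every term of $II$ contains one of the factors $w$ or $f_1-f$, which lie in the range of $\Pi$. So $f_{lo}$ is again negligible. What is left is at least cubic in functions whose $\cH^2$ norm is $O(N_1^2\delta')$. Since $k\ge10$, we get $|II|\le C(N_1^2\delta')^3\le\delta'^2m/Q$.

Finally $f_2-f_1$ lies in the range of $P$, and $Uf_1$, $Uf_2$ are $O(\Lambda)$ in $L^\infty$. Therefore
\[
|III|\le\|P\cT_t(f_1)\|\,\|f_2-f_1\|+C\Lambda^2\|f_2-f_1\|^2 .
\]
By \eqref{prod}, $P\cT_t(P_{\le R/D^5}f_1)$ is negligible. By \eqref{conf}, the rest of $f_1$ has norm $O(\delta')$. Hence $\|P\cT_t(f_1)\|\le C\Lambda^2\delta'$ and $|III|\le C\Lambda^2\delta'^2m/Q$.

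Since $Tm=2\pi\tau_*$, we have proved that
\begin{equation}\label{hofer}
\int_0^T\max_{\Psi_t(\Sigma_n)}|H_t-\tilde H_t|\,dt\le C\Lambda^{31}Q^{-1}\delta^2<\delta^2/4 .
\end{equation}

\step{Fourth step: the intersection}
We apply Lemma \ref{sympl} to
\[
\Sigma=\Psi_0(\Sigma_n)=w(0)+\Sigma_n,\qquad\mathcal I_t=\Phi_t^{-1}\circ\Psi_t\circ\Psi_0^{-1}.
\]
The Hamiltonian of $\mathcal I_t$ is $(\tilde H_t-H_t)\circ\Phi_t$. Its values on $\mathcal I_t(\Sigma)$ are those of $\tilde H_t-H_t$ on $\Psi_t(\Sigma_n)$. So \eqref{hofer} is the second assumption of the lemma.

For the first assumption, note that $w$ and $f_1-f$ lie in $E_0$. Thus for $j\ge1$ the $j$-th component of $\mathcal I_t\Psi_0z-\Psi_0z$ is that of
\[
(f-z)+(f_2-f_1)+(\Phi_t^{-1}\Psi_tz-\Psi_tz).
\]
The first term is bounded by \eqref{static}. The second has no component with $j>j_1$, and its norm is at most $CR^{-2s}\delta'\le\delta_{j_1}/10$, because $2s>2.9$. For the third, $\Psi_tz$ is bounded in $\cH^1$. Its $\cH^k$ norm is at most a power of $R$ independent of $C_1$, since $\|w\|_{\cH^k}\le(RD)^k$ and $\|f_2-f\|_{\cH^k}\le CN_1^k\delta'\le CR^k\Lambda^{12}$. Proposition \ref{frozen}, applied backward in time, then gives the bound $\delta_j/10$ as in \eqref{static}.

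So there are $z,z'\in\Sigma_n$ with $\Phi_T(w(0)+z')=\Psi_T(z)$. In particular
\[
\|\Pi\Phi_T(w(0)+z')-w(T)\|\le C\delta'.
\]
We let $n\to\infty$ with $R$ fixed. Along a subsequence, $z'$ converges in $\cH^k$ to a point $z_\infty\in\Sigma_\infty$, and the last inequality passes to the solution of \eqref{inter} with datum $w(0)+z_\infty$. By Proposition \ref{machine}(ii), this datum tends to $u_*$ in $\cH^s$, and
\[
\|u(T)\|_{\cH^s}\ge\|w(T)\|_{\cH^s}-C(RD)^s\delta'\ge\Lambda^{\gamma/2}/C\ge R^{6\kappa}\ge T^{2\kappa}.\qedhere
\]
\end{proof}

\noindent{\em Proof of Theorem \ref{main}.}
For $\sigma\in\{s,4\}$ and $M\in\mathbb N$, let $\mathcal F_M^\sigma$ be the set of $u_0\in\cH^\sigma$ such that $\|u(t)\|_{\cH^\sigma}\le M\la t\ra^\kappa$ for all $t\ge0$. It is closed in $\cH^\sigma$, by continuity of the flow. If no $\mathcal F_M^s$ has an interior point in $\mathcal O$, then (a) holds. Otherwise some $\mathcal F_{M'}^s$ contains a nonempty open set $\mathcal O'\subset\mathcal O$.

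Suppose that (b) fails for this set $\mathcal O'$. Then some $\mathcal F_M^4\cap\mathcal S$ has an interior point in $\mathcal O'\cap\mathcal S$ for the topology of $\mathcal S$. This topology is defined by the norms $\cH^k$, and finite combinations of Hermite functions are dense in it. So there are such a combination $u_*\in\mathcal O'$ and an integer $k\ge10$ for which the closed set $\mathcal F_M^4$ contains a neighborhood of $u_*$ in $\cH^k$. Proposition \ref{key} now provides data in $\mathcal O'$ with $\|u(T)\|_{\cH^s}\ge T^{2\kappa}$ for arbitrarily large $T$. This contradicts $\mathcal O'\subset\mathcal F_{M'}^s$.

The last assertion follows because $\cH^s$ and $\mathcal S$ are Baire spaces. \qed

\section*{Appendix}
\setcounter{equation}{0}

We prove Lemma \ref{sympl}. It relies on the following theorem of Polterovich \cite{Pol}, sharpened by Chekanov \cite{Chk}.

\smallskip
{\em Let $\Sigma$ be a closed Lagrangian submanifold of a geometrically bounded symplectic manifold. Assume that the symplectic areas of the discs with boundary on $\Sigma$ form a group $\alpha\mathbb Z$, with $\alpha>0$. Then a compactly supported Hamiltonian with $\int_0^T(\max F_t-\min F_t)\,dt<\alpha/2$ cannot displace $\Sigma$ from itself.}
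\smallskip

After a translation we may assume that $\Sigma=\prod\Sigma_j$, with $\Sigma_j=\Sigma(n_j,\delta_j)$. In the original space the small factors bound small discs. We remove these discs by changing the ambient manifold.

\subsection*{An embedding into the cotangent bundle}
Let $\mathcal U_j=\{v\in\C^{n_j}:v\cdot v\ne0\}$, where $v\cdot v=\sum v_i^2$. If $v$ is within $\delta_j/3$ of $\Sigma_j$, then $|v\cdot v|\ge(1-\frac23-\frac19)\delta_j^2$, so $v\in\mathcal U_j$. Every $v\in\mathcal U_j$ can be written as
\[
v=e^{i\vartheta}(X+iY),\qquad X,Y\in\R^{n_j},\quad X\cdot Y=0,\quad|X|>|Y|,
\]
uniquely up to $(\vartheta,X,Y)\mapsto(\vartheta+\pi,-X,-Y)$. With $\hat X=X/|X|$, the Liouville form is
\[
\tfrac12\Im(\bar v\cdot dv)=\tfrac12|v|^2d\vartheta-|X|\,Y\cdot d\hat X .
\]
Identify $\Sigma_j$ with $(S^1\times S^{n_j-1})/\pm$, and map $v$ to the covector
\[
\tfrac12(|v|^2-\delta_j^2)\,d\vartheta-|X|\,Y\cdot d\hat X\qquad\text{at the point }(\vartheta,\hat X).
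\]
This map pulls back the canonical form of $T^*\Sigma_j$ to the Liouville form minus the closed form $\frac12\delta_j^2d\vartheta$, so it is symplectic. It is injective, because $|X|^2+|Y|^2$ and $|X||Y|$ determine $|X|>|Y|$. It sends $\Sigma_j$ onto the zero section.

Hence $\mathcal U=\C^{n_0}\times\prod_{j\ge1}\mathcal U_j$ embeds symplectically as an open subset of the geometrically bounded manifold
\[
\mathcal X=\C^{n_0}\times T^*\Big(\prod_{j\ge1}\Sigma_j\Big),
\]
and $\Sigma$ becomes the product of $\Sigma_0$ with the zero section. On $\Sigma_0$ the Liouville form is $\frac12\delta_0^2d\vartheta$, and $\vartheta$ changes by a multiple of $\pi$ along a loop. The canonical form vanishes on the zero section. By Stokes' theorem, the areas of the discs in $\mathcal X$ with boundary on $\Sigma$ form the group $\frac\pi2\delta_0^2\mathbb Z$.

\subsection*{Proof of Lemma \ref{sympl}}
By the first assumption, $\mathcal I_t(\Sigma)\subset\mathcal U$ for all $t$. Multiply $F_t$ by a cutoff equal to $1$ near $\mathcal I_t(\Sigma)$ and supported in a small neighborhood of it inside $\mathcal U$. This does not change the motion of the points of $\Sigma$. If the neighborhood is small enough, the second assumption shows that the new Hamiltonian satisfies
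\[
\int_0^T(\max F_t-\min F_t)\,dt<\delta_0^2/2<\tfrac\pi4\delta_0^2 .
\]
We transport it to $\mathcal X$ and extend it by zero. The theorem quoted above shows that $\mathcal I_T(\Sigma)$ meets $\Sigma$. \qed

\end{document}
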